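\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
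\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\mass}{mass}

\title{Counting solvable extensions with multiple invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gundlach conjectured an asymptotic formula for the number of $G$-extensions of a number field whose basic invariants lie in intervals $(\delta X_i,X_i]$. We prove this formula for every solvable group $G$ and every number field, provided that the $X_i$ go to infinity in the order of a normal series with abelian quotients. The leading constant is given by the volume of a Brauer--Manin set, and the extensions equidistribute in this set. The same holds for embedding problems with solvable kernel.
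\end{abstract}

\section{Introduction}

Throughout, $K$ is a number field with absolute Galois group $\Gamma$, and $G$ is a finite group.

Malle's conjecture \cite{Mal} counts the $G$-extensions of $K$ by discriminant. Building on a question of Ellenberg and Venkatesh \cite{EV}, Gundlach \cite{Gun} proposed to count them by all tame invariants at once. The inertia at a tamely ramified prime is a nontrivial homomorphism $\widehat\Z(1)\to G$, and its orbit under $G\times\Gamma$ is the \emph{ramification type} of the prime. Number the types $1,\dots,m$, and let $\inv_i(L)$ be the product of the norms of the primes that have type $i$ in $L$. Fix $0<\delta<1$. For $X=(X_1,\dots,X_m)$, let $\cF(X)$ be the set of isomorphism classes of $G$-extensions $L|K$ with
\[
\delta X_i<\inv_i(L)\leq X_i\qquad\text{for }i=1,\dots,m.
\]

\begin{conjecture}[Gundlach]\label{conj}
We have $\#\cF(X)\sim CX_1\cdots X_m$ as $\min_iX_i\to\infty$, for some $C>0$.
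\end{conjecture}

This was proved for abelian groups in \cite{Gun}. Over $\Q$, Shankar and Thorne \cite{ST} treated $S_3$, Hansen and Zanoli \cite{HZ} treated $D_4$, and Hansen \cite{Han} treated $Q_8$. In \cite{LS1,LS2}, Loughran and Santens predict the leading constant in problems of this kind, as well as the distribution of the completions of the extensions.

For general solvable groups, the corresponding existence statements are already deep. Shafarevich showed that $G$ is a Galois group over $K$. Demeio \cite{Dem} recently showed that the completions can be prescribed, subject to the Brauer--Manin obstruction. The supersolvable case is due to Harpaz and Wittenberg \cite{HW}.

We prove the asymptotic formula for all solvable groups, under a condition on the relative sizes of the $X_i$. Let $G(t)$ be the normal subgroup generated by the types $i$ with $X_i\geq t$. Call $X$ \emph{$\kappa$-separated} if all $X_i$ are at least $\kappa$ and $G(t)/G(t^\kappa)$ is abelian for every $t\geq1$.

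\begin{theorem}\label{main}
Let $G$ be solvable. There is a constant $C>0$, given by \eqref{constant}, with the following property. For every $\varepsilon>0$ there is a $\kappa\geq1$ such that all $\kappa$-separated $X$ satisfy
\[
\left|\frac{\#\cF(X)}{X_1\cdots X_m}-C\right|<\varepsilon.
\]
In particular, $\#\cF(X)\sim CX_1\cdots X_m$ if all $X_i\to\infty$ and $\log X_i/\log X_j\to\infty$ whenever the type $i$ lies deeper in the derived series of $G$ than the type $j$.
\end{theorem}

Types of the same depth need not be compared, so for abelian $G$ we recover Conjecture~\ref{conj}. For fixed $\kappa$, the points $(\log X_i)_i$ with $X$ being $\kappa$-separated include all large points of an open cone. On such a cone the theorem determines the order of magnitude of $\#\cF(X)$.

The theorem does not settle Conjecture~\ref{conj} for nonabelian $G$. For example, let $G$ be dihedral of order $2p$, and let the invariant of the reflections grow much faster than the others. The conjecture then concerns the average $p$-torsion in ring class groups of quadratic fields, which is a problem of Cohen--Lenstra type. We prove nothing in that range.

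To describe $C$, let $F_i|K$ be the field corresponding to the transitive $\Gamma$-set of $G$-conjugacy classes in the type $i$. We equip $\prod_v\Hom(\Gamma_v,G)$ with the measure
\[
\sigma=\prod_{i=1}^m\Res_{s=1}\zeta_{F_i}(s)\cdot\prod_v\sigma_v,
\qquad
\sigma_v(\{\psi\})=\frac1{\#G}\prod_{i=1}^m\frac1{\inv_i(\psi)\,\zeta_{F_i,v}(1)}.
\]
Here $\zeta_{F_i,v}$ is the Euler factor above $v$, taken to be $1$ at archimedean places, and $\inv_i(\psi)$ is the norm of $v$ if $\psi$ is tame of type $i$ and is $1$ otherwise. Let $B$ be the unramified Brauer group of $BG$ modulo constants, a finite group defined in section~\ref{brauer}. Let $\Omega$ be the set of tuples $(\psi_v)_v$ orthogonal to $B$. Then
\begin{equation}\label{constant}
C=(1-\delta)^m\cdot\frac{\#Z(G)\cdot\#B}{\#\Hom(G,K^\times)}\cdot\sigma(\Omega).
\end{equation}
This has the shape predicted by Loughran and Santens. We also obtain equidistribution.

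\begin{theorem}\label{equi}
Let $G$ be solvable and let $X$ run through $\kappa$-separated tuples with $\kappa\to\infty$. Then the completions of the extensions in $\cF(X)$, up to conjugation at each place, equidistribute with respect to $\sigma|_\Omega$. In particular, the completions at finitely many primes $\p\nmid\#G$ become independent, with laws proportional to $\sigma_\p$.
\end{theorem}

This is a quantitative form of the theorems of Shafarevich and Demeio just quoted, and its proof uses neither. Both of our theorems follow from Theorem~\ref{general}, which counts the solutions of an embedding problem with solvable kernel and allows us to restrict the ramification types.

We argue by induction along the normal series, summing over fibers as in \cite{ALOWW}. A fiber can be empty for local reasons, and it has its own Brauer--Manin obstruction. Both effects have to be averaged exactly. The obstruction is an arithmetic Chern--Simons invariant in the sense of Kim \cite{Kim}. In sections~\ref{twisted} and~\ref{rough} we show that it oscillates unless the Brauer class extends to an unramified class of the total space. Section~\ref{induction} carries out the induction.

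Relative Brauer classes and their third differences are central to \cite{Dem}, where they are combined with an idea of Smith to find one unobstructed fiber. Lemma~\ref{trilinear} is related to the trilinear large sieve for R\'edei symbols of Koymans and Smith \cite{KS}. Our way of isolating main terms is modeled on the linked variables of Heath-Brown \cite{HB} and of Fouvry and Kl\"uners \cite{FK}.

\paragraph{Notation} We write $|\fa|$ for the norm of an ideal and $e(x)=\exp(2\pi ix)$. For each place $v$ we fix a decomposition group $\Gamma_v\subseteq\Gamma$, and $j_v$ is the invariant map on the Brauer group of $K_v$. A subscript $v$ on a homomorphism denotes its restriction to $\Gamma_v$. The largest quotient of $\Gamma$ unramified outside $S$ is $\Gamma^S$, and $|S|=2\prod_{\p\in S}|\p|$. In estimates, $c$ and $C$ denote positive constants that may change from line to line. For Poitou--Tate duality we refer to \cite[sections 8.6 and 8.7]{NSW}.

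\section{Brauer classes}\label{brauer}

Fix $n_0\geq1$. Let $\mu$ be the group of roots of unity whose order divides a power of $n_0$, written additively. Let $\widehat\mu$ be its Tate module, with a fixed generator $\zeta$, and put $U=\Gal(K(\mu)|K)$. A \emph{$U$-group} is a profinite group with a surjection onto $U$ whose kernel is finite of order dividing a power of $n_0$. Homomorphisms between groups over $U$ are understood to be compatible with the maps to $U$.

Cochains are continuous and normalized, and have values in $\mu$ unless stated otherwise. We often omit inflation maps. The group $H^3(H,\mu)$ vanishes for $H=\Gamma$ and $H=\Gamma_v$. It also vanishes for $H=\Gamma^S$ if $S$ contains the places dividing $n_0\infty$. The groups $H^2(\Gamma,\mu)$ and $H^2(\Gamma_v,\mu)$ are the $n_0$-primary parts of the Brauer groups.

For commuting elements that act trivially on $\mu$, and for cochains $\eta$, $\omega$ of degrees $2$, $3$, put
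\[
\eta(a\wedge b)=\iota_a\eta(b)=\eta(a,b)-\eta(b,a),\qquad
\iota_a\omega(b,c)=\omega(a,b,c)-\omega(b,a,c)+\omega(b,c,a).
\]
Here $b$ and $c$ only need to commute with $a$, and we have $\iota_ad\eta=-d\iota_a\eta$. For an abelian group $V$, the map $\eta\mapsto\eta(\cdot\wedge\cdot)$ identifies $H^2(V,\mu)$ with $\Hom(\wedge^2V,\mu)$.

For a cochain $f$, write $f^g(x_1,\dots,x_k)=g^{-1}f(gx_1g^{-1},\dots,gx_kg^{-1})$. The usual homotopy $h_g$ satisfies
\begin{equation}\label{homotopy}
f^g-f=dh_gf+h_gdf.
\end{equation}
It commutes with pullback, and $h_1=0$.

Let $P$ be a group over $U$ and $N$ a closed normal subgroup acting trivially on $\mu$. Put $N^*=\Hom(N,\mu)$, and let $H^j(P;N)$ be the cohomology of $C^\bullet(P)/C^\bullet(P/N)$. It is computed by the Hochschild--Serre spectral sequence with its bottom row removed. So $H^1(P;N)=(N^*)^P$, and
\begin{equation}\label{hs}
0\to H^1(P/N,N^*)\to H^2(P;N)\to H^2(N,\mu)
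\end{equation}
is exact. If $N_1$ is a second such subgroup and $N\cap N_1=1$, we let $H^j(P;N,N_1)$ be the cohomology of $C^\bullet(P)/(C^\bullet(P/N)+C^\bullet(P/N_1))$. The corresponding spectral sequence is
\begin{equation}\label{hs2}
H^i\big(P/NN_1,H^j(N\times N_1;N,N_1)\big)\Rightarrow H^{i+j}(P;N,N_1).
\end{equation}
By the K\"unneth formula, $H^1(P;N,N_1)=0$, and $\eta\mapsto\eta(\cdot\wedge\cdot)$ gives
\begin{equation}\label{double}
H^2(P;N,N_1)\cong\Hom(N^{\mathrm{ab}}\otimes N_1^{\mathrm{ab}},\mu)^P.
\end{equation}

Now let $\Pi$ be a $U$-group and let $N\subseteq\ker(\Pi\to U)$ be normal in $\Pi$. Put $h(N)=\#(N^*)^\Pi$. A \emph{type} is a $\Pi$-orbit of nontrivial homomorphisms $\tau:\widehat\mu\to N$. Let $\Pi_\tau$ be the stabilizer of $\tau$. Pulling back $b\in H^2(\Pi;N)$ along $\widehat\mu\rtimes\Pi_\tau\to\Pi$ gives the \emph{residue}
\[
\partial_\tau b\in H^2(\widehat\mu\rtimes\Pi_\tau;\widehat\mu)\subseteq\Hom(\Pi_\tau,\Q/\Z).
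\]
Let $\cC$ be a set of types that generates $N$, in the sense that the images of their members do. We define $B(N,\cC)$ to be the group of classes with zero residues at these types. This is a form of the partially unramified Brauer group of \cite{LS1}. The group $B$ of the introduction is obtained from $n_0=\#G$, $\Pi=G\times U$, $N=G$ and the set of all types.

\begin{lemma}\label{inflation}
The group $B(N,\cC)$ is finite. It does not change if $\Pi$ is replaced by a profinite group $P$ that contains $N$ as a normal subgroup and maps onto $\Pi$ by a map that is the identity on $N$.
\end{lemma}
\begin{proof}
The residue of $\xi\in H^1(\Pi/N,N^*)$ is $g\mapsto\pm\xi(g)\circ\tau$. Since $\cC$ generates $N$, a class $\xi$ with zero residues vanishes on the open subgroup fixing all $\tau$. Finiteness follows from \eqref{hs}.

Let $N_1=\ker(P\to\Pi)$. By \eqref{double}, the sequence $0\to H^2(\Pi;N)\to H^2(P;N)\to\Hom(N_1,N^*)$ is exact. Up to sign, the image of $b$ composed with $\tau$ is the restriction of $\partial_\tau b$ to $N_1$. So this image vanishes if the residues do.
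\end{proof}

Let $\rho:\Gamma\to\Pi/N$ be surjective. We call a finite set $S$ of places \emph{admissible} if it contains the places dividing $n_0\infty$ and those where $\rho$ ramifies. Put $E=\Gamma\times_{\Pi/N}\Pi$ and $E^S=\Gamma^S\times_{\Pi/N}\Pi$. Lifts of $\rho$ to $\Pi$ are sections of $E\to\Gamma$.

For $\p\notin S$, a lift of $\rho_\p$ is given by its inertia $\tau:\widehat\mu\to N$ and an element of $\Pi_\tau$ above $\rho(\Frob_\p)$. Let $F_i|K$ correspond to the transitive $\Gamma$-set of $N$-conjugacy classes in the type $i$. The classes fixed by $\Frob_\p$ correspond to the primes $\fP|\p$ of $F_i$ of relative degree one, and each class accounts for exactly $\#N$ lifts. We write $a_{i,\p}$ for the number of these primes.

Represent $b\in H^2(E;N)$ by a cochain $\beta$ and choose $c\in C^2(\Gamma)$ with $dc=d\beta$. For local lifts $\psi=(\psi_v)_v$, almost all unramified, the Brauer--Manin pairing is
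\[
\langle b,\psi\rangle=\sum_vj_v(\psi_v^*\beta-c).
\]
It depends only on the $N$-conjugacy classes of the $\psi_v$, and it vanishes on global lifts. Suppose that $\beta$ and $c$ come from $E^S$ and $\Gamma^S$, and that $\p\notin S$. The invariant of a tame Brauer class is its residue evaluated at Frobenius. With the appropriate sign convention, a lift $\psi_\p$ with inertia $\tau$ therefore satisfies
\begin{equation}\label{residue}
j_\p(\psi_\p^*\beta-c)=\partial_\tau b\,(\psi_\p(\Frob_\p)).
\end{equation}
If only $(\psi_v)_{v\in S}$ is given, we complete it by unramified lifts. If $\tau$ has type $i$ and $\partial_\tau b$ is trivial on the centralizer $Z_N(\tau)$, then $\partial_\tau b$ is a character $\partial_ib$ of $\Gal(\ol K|F_i)$. It factors through a ray class group $\Cl_i$ of $F_i$ that is independent of $b$. We can take the modulus to have norm $\ll|S|^C$ and to be divisible by exactly the places above $S$.

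A \emph{local condition} is a product $\Lambda=\prod_{v\in S}\Lambda_v$, where $\Lambda_v$ is a nonempty set of lifts of $\rho_v$ that is stable under conjugation by $N$. We put
\[
\vol(\Lambda)=\prod_{v\in S}\frac{\#\Lambda_v}{\#N},\qquad
\widehat\Lambda(b)=\frac1{\#\Lambda}\sum_{\psi\in\Lambda}e(\langle b,\psi\rangle).
\]

Let $N'\subseteq N$ be normal in $\Pi$ with $M=N/N'$ abelian, and let $\cD$ be a set of types whose images generate $M$. Consider a tuple $\fa=(\fa_i)_{i\in\cD}$ of squarefree ideals of the fields $F_i$, whose prime factors have relative degree one and lie over distinct primes outside $S$. Each prime factor determines an $N$-class of homomorphisms $\widehat\mu\to N$, hence a homomorphism $\widehat\mu\to M$. We say that a lift $\varphi:\Gamma\to\Pi/N'$ of $\rho$ has \emph{ramification} $\fa$ if it has this inertia at these primes and is otherwise unramified outside $S$. For $b\in H^2(E^S;N)$, put
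\[
Z_b(\fa)=\frac1{\#M\cdot(\#N')^{\#S}}\sum_{\varphi\text{ of ramification }\fa}\ \sum_{\psi\in\Lambda\text{ lifting }(\varphi_v)_{v\in S}}e(\langle b,\psi\rangle).
\]

\begin{lemma}\label{pt}
\
\begin{enumerate}[label=\alph*)]
\item If $\rho$ has no lift to $\Pi/N'$, then $\sum_{b\in B(N,\cC)}\widehat\Lambda(b)=0$.
\item Otherwise,
\[
Z_b(\fa)=\frac{\vol(\Lambda)}{h(M)}\sum_{\xi\in H^1(\Gamma^S,M^*)}\widehat\Lambda(b+\xi)\,e\Big(\sum_{i\in\cD}\partial_i\xi(\fa_i)\Big).
\]
The right-hand side is a function on $\prod_{i\in\cD}\Cl_i$ whose absolute value has mean $O(\vol(\Lambda))$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) The obstruction to lifting is a nonzero class in $\Sha^2(K,M)$, so it pairs nontrivially with some $\xi\in\Sha^1(K,M^*)$. Write its inflation to $E/N'$ as $dx$ with $x\in C^1(E/N',M)$. The cochain $x\cup\xi$ represents $\pm\xi$ in $H^2(E/N';M)$, and Tate's cochain formula for the pairing is the formula for $\pm\langle\xi,\psi\rangle$. The residues of $\xi$ vanish by Chebotarev's theorem. Hence $\langle\cdot,\psi\rangle$ is a nontrivial character of $B(N,\cC)$ for every $\psi$.

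b) The lifts form a torsor under $Z^1(\Gamma,M)$. Fix $\psi\in\Lambda$ and let $O_v$ be the $M$-conjugacy class of $\psi_v\bmod N'$. By the Poitou--Tate sequence and \eqref{residue}, a lift with ramification $\fa$ and with $\varphi_v\in O_v$ for $v\in S$ exists if and only if $\langle\xi,\psi\rangle+\sum_i\partial_i\xi(\fa_i)=0$ for all $\xi\in H^1(\Gamma^S,M^*)$. By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, the number of such lifts is then
\[
\frac{\#M\cdot\#H^1(\Gamma^S,M^*)}{h(M)}\prod_{v\in S}\frac{\#O_v}{\#M}.
\]
Summing over $\psi$ gives the formula. For each $\psi$, the sum over $\xi$ is nonnegative. Its mean is the number of $\xi$ with all $\partial_i\xi=0$, which is bounded as in the proof of Lemma~\ref{inflation}.
\end{proof}

\begin{lemma}\label{small}
If a class in $H^2(\Gamma^S,M^*)$ vanishes in $H^2(\Gamma,M^*)$, then it vanishes in $H^2(\Gamma^{S_1},M^*)$ for some $S_1\supseteq S$ with $|S_1|\leq|S|^C$.
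\end{lemma}
\begin{proof}
The class is locally trivial, so it corresponds to a character $\epsilon$ of $\Sha^1(\Gamma^S,M)$. Enlarging $S$ shrinks this group and restricts $\epsilon$. In particular, $\epsilon$ is trivial on $\Sha^1(K,M)$.

Let $L$ be the splitting field of $M$. By \cite{LMO}, every conjugacy class of $\Gal(L|K)$ is the Frobenius class of a prime of norm at most $|S|^C$. After adding one such prime for each class to $S$, the kernel of the restriction $\Sha^1(\Gamma^S,M)\to\Hom(\Cl_L,M)$ lies in $\Sha^1(K,M)$. So $\epsilon$ comes from an element of $\Cl_L\otimes\Hom(M,\Q/\Z)$. This element involves a bounded number of ideal classes. Represent them by ideals of norm at most $|S|^C$ and add the primes below these ideals to $S$. Then $\epsilon$ becomes trivial.
\end{proof}

\section{Embedding problems}

Keep $\Pi$, $N$ and $\cC$ as above. A \emph{problem} consists of a surjection $\rho:\Gamma\to\Pi/N$, an admissible set $S$, a local condition $\Lambda$, and numbers $X_i$ for $i\in\cC$. Consider the lifts $\psi:\Gamma\to\Pi$ of $\rho$ such that
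\begin{itemize}
\item $\psi_v\in\Lambda_v$ for all $v\in S$,
\item all ramified primes outside $S$ have types in $\cC$, and
\item for each $i\in\cC$, the norms of the primes of type $i$ outside $S$ have their product in $(\delta X_i,X_i]$.
\end{itemize}
Let $\cN$ be the number of these lifts divided by $\#N$. Put
\begin{gather*}
\fS_\cC(y)=\lim_{s\to1^+}(s-1)^{\#\cC}\prod_{\p\notin S,\ |\p|>y}\Big(1+\sum_{i\in\cC}a_{i,\p}|\p|^{-s}\Big),\\
V=\vol(\Lambda)\,\fS_\cC(1)\prod_{i\in\cC}(1-\delta)X_i,\qquad
\cB=\frac1{h(N)}\sum_{b\in B(N,\cC)}\widehat\Lambda(b).
\end{gather*}
Comparing Euler factors gives
\begin{equation}\label{euler}
\fS_\cC(y)=\exp(O(1/y))\prod_{i\in\cC}\Big(\Res_{s=1}\zeta_{F_i}(s)\prod_{\p\in S\text{ or }|\p|\leq y}\zeta_{F_i,\p}(1)^{-1}\Big).
\end{equation}
We will use the standard bounds $D^{-C}\ll\Res_{s=1}\zeta_F(s)\ll(\log2D)^C$ for fields $F$ of bounded degree and absolute discriminant $D$.

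Fix an open normal subgroup $\Pi_0$ of $\Pi$ that is sufficiently small in terms of $\Pi$. The requirements are given in section~\ref{twisted}. It meets $N$ trivially, so we can also view it as a subgroup of $\Pi/N$.

\begin{theorem}\label{general}
Let $\cC=\cC_1\sqcup\dots\sqcup\cC_r$ generate $N$. Let $N_k$ be generated by $\cC_1,\dots,\cC_k$, and assume that all $N_k/N_{k-1}$ are abelian. Consider a sequence of problems in which
\begin{enumerate}[label=(\roman*)]
\item $\log|S|=o(\log X_i)$ for all $i$,
\item $\log X_i\asymp\log X_j$ if $i$ and $j$ lie in the same block $\cC_k$,
\item $\log X_j=o(\log X_i)$ if $j$ lies in a later block than $i$.
\end{enumerate}
Then $\cN\ll V$. Suppose in addition that there is a number $Y=(\min_iX_i)^{o(1)}$ such that all nontrivial irreducible characters $\chi$ of $\Pi/N\Pi_0$ satisfy
\begin{equation}\label{cheb}
\sum_{Y_1<|\p|\leq Y_2}\frac{\chi(\rho(\Frob_\p))}{|\p|}=o(1)\qquad\text{uniformly for }Y\leq Y_1<Y_2.
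\end{equation}
Then $\cN=(\cB+o(1))V$.
\end{theorem}

If $\rho$ is fixed, then \eqref{cheb} holds by Chebotarev's theorem. We let $\rho$ and $S$ vary for the sake of the induction.

\begin{proof}[Proof of Theorems \ref{main} and \ref{equi}]
Take $\Pi=G\times U$, $N=G$, and all types. Consider a sequence of $\kappa$-separated tuples with $\kappa\to\infty$. It suffices to prove the claims along a subsequence, so we may assume that all ratios $\log X_i/\log X_j$ converge in $[0,\infty]$. This divides the types into blocks that satisfy (ii) and (iii). If $t$ is the smallest $X_i$ in $\cC_k$, then eventually $G(t)=N_k$ and $G(t^\kappa)\subseteq N_{k-1}$. So $N_k/N_{k-1}$ is abelian.

Fix an admissible $S$ and a tuple $\psi=(\psi_v)_{v\in S}$. Let $\Lambda_v$ be the conjugacy class of $\psi_v$, and apply Theorem~\ref{general} with the bounds $X_i/\prod_{v\in S}\inv_i(\psi_v)$. We have $\cB=\#B/\#\Hom(G,K^\times)$ if $\psi$ is orthogonal to $B$, and $\cB=0$ otherwise. Also,
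\[
V=(1-\delta)^mX_1\cdots X_m\cdot\sigma\Big(\Lambda\times\prod_{v\notin S}\Hom(\Gamma_v,G)\Big).
\]
By \eqref{residue}, membership in $\Omega$ only depends on the places dividing $\#G\cdot\infty$. The homomorphisms we count are surjective, since their images meet all conjugacy classes. Each $G$-extension therefore corresponds to $\#G/\#Z(G)$ of them. This proves Theorem~\ref{equi}, and summing over $\Lambda$ gives \eqref{constant}. Finally, $\sigma(\Omega)>0$ because $\Omega$ is open and contains the trivial homomorphism.
\end{proof}

\begin{remark}
The same argument applies when some invariants are fixed instead of growing, provided that the other types generate $G$ and their bounds are separated. Fixing an invariant amounts to finitely many choices of a local condition. The constant can be zero in this case.
\end{remark}

\section{Analytic estimates}

In this section, $F$ is an extension of $K$ of bounded degree, with $d=[F:\Q]$ and $D=|\disc F|$. Constants may depend on the degree.

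\begin{lemma}\label{sieve}
Let $\ff$ be a modulus of $F$, let $y\geq2$ and $s\geq1$, and let $\mathcal P$ be a set of primes of $F$ lying over primes of $K$ of norm at most $y$. Assume $Z\geq(D|\ff|y^s)^C$. The number of ideals in a given ray class modulo $\ff$ that have norm in $(\delta Z,Z]$ and no prime factor in $\mathcal P$ is
\[
(1+O(e^{-s}))\,\frac{(1-\delta)Z}{\#\Cl_\ff}\,\Res_{1}\zeta_F\prod_{\fP\in\mathcal P\text{ or }\fP|\ff}(1-|\fP|^{-1}).
\]
\end{lemma}
\begin{proof}
By the convexity bound for Hecke L-functions, the number of ideals of norm at most $Z$ in a ray class equals the expected main term up to $O((D|\ff|)^CZ^{1-c})$. Now apply the fundamental lemma of the sieve \cite[Fundamental Lemma 6.3]{IK} with level $y^{ds}$.
\end{proof}

The use of H\"older's inequality in the next lemma goes back to \cite[section 21]{FI}.

\begin{lemma}\label{large}
Let $2\leq P\leq Y^k$. Let $\fQ$ range over a set of primes of $F$ with norms in $[Y,2Y]$, and let $|f(\fQ)|\leq1$. Suppose that $\fQ\fa=(\alpha_\fQ)$ for a fixed integral ideal $\fa$, and that all conjugates of $\alpha_\fQ$ are $\ll(DY)^{1/d}$. Let $\p$ range over a set of primes of $K$ with norms in $[P,2P]$, and let $\chi_\p$ be a nontrivial character of $(\mathcal O_F/\p\mathcal O_F)^\times$, extended by zero. Then
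\[
\sum_\p\Big|\sum_\fQ f(\fQ)\chi_\p(\alpha_\fQ)\Big|\ll_kD^C\,PY\min(P,Y)^{-c},
\]
with $c$ and $C$ independent of $k$.
\end{lemma}
\begin{proof}
We may assume $D\leq\min(P,Y)$. Let $j$ be the least integer with $Y^j\geq P^{4d}$. Products of $j$ of the elements $\alpha_\fQ$ lie in a ball of radius $H\asymp_k(DY)^{j/d}$, and each product arises at most $j!$ times. By the inequalities of H\"older and Cauchy--Schwarz, the $j$-th power of our sum is
\[
\ll_kP^{j-1}Y^{j/2}\Big(\sum_\alpha\Big|\sum_\p\epsilon_\p\chi_\p(\alpha)\Big|^2\Big)^{1/2},
\]
where $|\epsilon_\p|=1$ and $\alpha$ ranges over all integers in the ball. The diagonal terms contribute $O(PH^d)$ to the sum in parentheses. For $\p\neq\p'$, the character $\chi_\p\ol{\chi_{\p'}}$ sums to zero over every fundamental cell of the lattice $|\p\p'|\mathcal O_F$. There is such a cell of diameter $O(P^2D)$, so the other terms contribute $O(P^4DH^{d-1})=O(PH^d)$. Our sum is therefore $\ll_kD^{1/2}P^{1-1/2j}Y$. Finally, $P^{1/j}\geq\min(P,Y)^{1/(4d+1)}$.
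\end{proof}

We also need the following consequence of \cite[Theorem 1.9]{LOS}.

\begin{theorem}[Lemke Oliver--Smith]\label{los}
Let $\varepsilon>0$. There are $c,C>0$ such that, among the nontrivial Galois extensions $F|K$ of bounded degree with $D\leq Z$, all but $O(Z^\varepsilon)$ have the following property. Every faithful irreducible character $\chi$ of $\Gal(F|K)$ satisfies
\[
\Big|\sum_{|\p|\leq H}\chi(\Frob_\p)\Big|\leq H\exp(-c\sqrt{\log H})\qquad\text{for all }H\geq(\log Z)^C.
\]
\end{theorem}

\section{Twisted sums}\label{twisted}

Fix a $U$-group $A$, an abelian normal subgroup $M\subseteq\ker(A\to U)$, and a cocycle $\omega\in Z^3(A,\mu)$. Put $\Delta=A/M$. Let $\rho:\Gamma\to\Delta$ be surjective and let $S$ be admissible. We write $\ol E=\Gamma\times_\Delta A$ and $\ol E^S=\Gamma^S\times_\Delta A$. Lifts in this section are lifts to $A$.

A \emph{framing} of a local or global lift $\varphi$ is a cochain $c$ with $dc=\varphi^*\omega$, taken up to coboundaries. Framings always exist. A \emph{weight} at $v$ is a complex function on framed lifts of $\rho_v$ such that
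\[
w(\varphi,c+z)=e(-j_v(z))\,w(\varphi,c)\qquad\text{for }z\in H^2(\Gamma_v,\mu).
\]
An element $g\in M$ acts on framed lifts by $(\varphi,c)\mapsto(g\varphi g^{-1},c+\varphi^*h_g\omega)$. We call $w$ \emph{invariant} if this action preserves it. For $\p\notin S$, an unramified lift has a unique unramified framing. Let $w^{\mathrm{ur}}$ be the invariant weight that is $1$ on these pairs and $0$ on ramified lifts. Given weights $w_v$, almost all equal to $w^{\mathrm{ur}}$, and a global lift $\varphi$, the number
\[
W(\varphi)=\prod_vw_v(\varphi_v,c_v)
\]
is independent of the global framing $c$, by the reciprocity law. Weights that we do not specify are $w^{\mathrm{ur}}$.

We want to find cancellation in $\sum_\varphi W(\varphi)$ as the ramified primes vary. The trivial bound comes from class field theory: there are $\ll|S|^CC^k$ lifts that are unramified outside $S$ and $k$ further given primes.

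Call $\p\notin S$ \emph{split} if $\rho(\Gamma_\p)$ lies in a fixed small open normal subgroup $\Pi_0$ of $A$. The tame quotient of $\Gamma_\p$ has generators $s,t$ with $sts^{-1}=t^q$, where $q=|\p|$ and $t$ maps to $\zeta\in\widehat\mu$. At a split prime, a lift $\varphi$ has values in $M\times\Pi_0$. We write $\varphi(t),\varphi(s)$ for the components in $M$, which can be arbitrary. Every framing comes from the tame quotient. For a cochain on this quotient, put
\[
\textstyle\int c=c(t^q,s)-c(s,t)+\sum_{j=1}^{q-1}c(t^j,t).
\]
This vanishes on coboundaries and induces an isomorphism $H^2(\Gamma_\p,\mu)\to\mu$. So there is a faithful character $e_\p$ of $\mu$ with $e_\p(\int z)=e(j_\p(z))$. For $m\in M$ and a function $\chi:M\to\mu$ we obtain the weight
\[
w_{m,\chi}(\varphi,c)=\mathbf 1_{\varphi(t)=m}\cdot e_\p\big(\chi(\varphi(s))-\textstyle\int c\big).
\]

Suppose that $c$ is pulled back from a fixed cochain $\eta$. If $\Pi_0$ is small, then $\eta$ is insensitive to $\Pi_0$ and $q-1$ is highly divisible. Hence
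\begin{equation}\label{torus}
\textstyle\int c=\eta(t\wedge s),
\end{equation}
where $t$ and $s$ stand for their images with the $\Pi_0$-components removed. Only finitely many groups and cochains occur in the proof of Theorem~\ref{general}, and they depend only on $\Pi$. We choose $\Pi_0$ last, so that \eqref{torus} holds for all of them and $\Pi_0$ is contained in all subgroups $\Delta_1$ chosen below.

Let $\lambda(a,b,c)=\iota_a\omega(b\wedge c)$. This is the restriction of the class of $\omega|_M$ to $\wedge^3M\subseteq H_3(M)$, so it is an equivariant alternating trilinear form on $M$. \emph{Up to and including Lemma~\ref{bilinear}, we assume $\lambda=0$.}

A \emph{label} is a pair $\ell=(m,\chi)$ with $d\chi=-\iota_m\omega$ on $M$. Since $\lambda=0$, the labels with given $m$ form a torsor under $M^*$. So there are $(\#M)^2$ labels, and their weights $w_\ell=w_{m,\chi}$ are an orthogonal basis of the space of weights at a split prime. These weights are invariant, since $h_g\omega(a\wedge b)=\pm\lambda(g,a,b)$ for $g,a,b\in M$.

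Let $n=(\#M)^2$, let $\Delta_1$ be a small open normal subgroup of $\Delta$, and let $R=\Z[\Delta]\otimes_{\Z[\Delta_1]}\mu_n$. We write $\zeta$ also for its image in $\mu_n\subseteq R$. For a label $\ell=(m,\chi)$, let $\pi_\ell:R\to M$ be the equivariant map with $\zeta\mapsto m$. Define $\act,\pr:R\rtimes A\to A$ by $\act(r,a)=\pi_\ell(r)a$ and $\pr(r,a)=a$.

\begin{lemma}\label{label}
If $\Delta_1$ is small enough, then for each label $\ell=(m,\chi)$ there are $\eta_\ell\in C^2(R\rtimes A)$ and $\omega_\ell\in Z^3(R\rtimes\Delta)$, vanishing on $A$ and on $\Delta$ respectively, such that
\begin{equation}\label{eta}
\act^*\omega-\pr^*\omega=d\eta_\ell+\omega_\ell.
\end{equation}
They can be chosen so that the function $\chi_\ell(r,a)=\eta_\ell(r\wedge a)$ on $R\times M$ satisfies $\chi_\ell(\zeta,\cdot)=\chi$. For $g\in A$,
\begin{equation}\label{star}
g^{-1}\chi_\ell(gr,ga)-\chi_\ell(r,a)=h_g\omega(\pi_\ell r\wedge a).
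\end{equation}
\end{lemma}
\begin{proof}
We show that $\act^*\omega$ vanishes in $H^3(R\rtimes A;R,M)$, using \eqref{hs2}. The group $H^3(R\times M;R,M)$ is dual to an extension of $\Tor(R,M)$ by $(\wedge^2R\otimes M)\oplus(R\otimes\wedge^2M)$. Our class is pulled back from the analogous group for $\ol R=R/(\#M)R$. There it vanishes on the tensor terms because $\lambda=0$. The map $\Tor(R,M)\to\Tor(\ol R,M)$ is zero, so the class vanishes on $R\times M$.

It therefore lies in $H^1(\Delta,\Hom(R\otimes M,\mu))$, which is $H^1(\Delta_1,\Hom(\mu_n\otimes M,\mu))$ by Shapiro's lemma. Shrinking $\Delta_1$ restricts this class, and so eventually kills it. Thus $\act^*\omega$ is a coboundary plus cochains inflated from $A$ and from $R\rtimes\Delta$. Subtracting the inflation of the restriction to $A$ gives \eqref{eta}.

By \eqref{eta}, the pair $(m,\chi_\ell(\zeta,\cdot))$ is a label. By \eqref{double}, we can change $\chi_\ell$ by any element of $\Hom(R\otimes M,\mu)^\Delta\cong M^*$. So we can arrange $\chi_\ell(\zeta,\cdot)=\chi$. For \eqref{star}, apply \eqref{homotopy} to $\eta_\ell$ and evaluate at $r\wedge a$. The terms coming from $dh_g\eta_\ell$, $\pr^*\omega$ and $\omega_\ell$ vanish.
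\end{proof}

Let $y$ be a local or global cocycle with values in $R$, viewed as a homomorphism to $R\rtimes\Delta$, and let $c'$ be a framing of $y$ for $\omega_\ell$. By \eqref{eta}, we can use it to twist framed lifts:
\[
(y,c')*(\varphi,c)=\big(\pi_\ell(y)\varphi,\ c+c'+(y,\varphi)^*\eta_\ell\big).
\]
Applying \eqref{homotopy} to $\eta_\ell$ shows that conjugating the two arguments by $r\in R$ and $g\in M$ conjugates the result by $\pi_\ell(r)g$. For a weight $w$ at $\p\notin S$, let $(\Av_\ell w)(\varphi,c)$ be the mean of $w((y,c')*(\varphi,c))$ over all unramified $y$ with their unramified framings. If $w$ is invariant, then so is $\Av_\ell w$, and the term being averaged depends only on the cohomology class of $y$.

We call $\ell'=(m',\chi')$ \emph{orthogonal} to $\ell$ if $\chi'(\pi_\ell r)+\chi_\ell(r,m')=0$ for all $r\in R$.

\begin{lemma}\label{local}
Consider a split prime.
\begin{enumerate}[label=\alph*)]
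\item We have $\Av_\ell w_{\ell'}=w_{\ell'}$ if $\ell'$ is orthogonal to $\ell$, and $\Av_\ell w_{\ell'}=0$ otherwise.
\item If $\varphi$ is unramified and $y(t)=\zeta$, then $w_\ell((y,c')*(\varphi,c))/w^{\mathrm{ur}}(\varphi,c)$ depends only on $(y,c')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $r=y(s)$ and $a=\varphi(s)$. In a), formula \eqref{torus} shows that twisting multiplies $w_{\ell'}$ by $e_\p$ of
\[
\chi'(a+\pi_\ell r)-\chi'(a)-\eta_\ell\big((0,m')\wedge(r,a)\big).
\]
By \eqref{eta}, this function on $R\times M$ has coboundary zero, so it is a homomorphism. It vanishes for $r=0$. It therefore equals its value at $a=0$, which is $\chi'(\pi_\ell r)+\chi_\ell(r,m')$.

In b), the quotient is $e_\p(f(r,a)-\int c')$, where $f(r,a)=\chi(a+\pi_\ell r)-\eta_\ell((\zeta,0)\wedge(r,a))$. Here $df=-\iota_\zeta\omega_\ell$ is inflated from $R$. Hence $f(r,a)=f(r,0)+f(0,a)$, and $f(0,a)=\chi(a)-\chi_\ell(\zeta,a)=0$.
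\end{proof}

Let $\Theta$ be the set of cochains $\theta\in C^2(M)$, up to coboundaries, such that $d\theta=\omega|_M$ and
\begin{equation}\label{invariant}
g^{-1}\theta(ga\wedge gb)-\theta(a\wedge b)=h_g\omega(a\wedge b)\qquad\text{for all }g\in A\text{ and }a,b\in M.
\end{equation}
These are the trivializations of $\omega|_M$ that are invariant under $\Delta$. The label $(m,\chi)$ \emph{belongs} to $\theta$ if $\chi=\iota_m\theta$.

\begin{lemma}\label{theta}
\
\begin{enumerate}[label=\alph*)]
\item If $\ell$ belongs to $\theta\in\Theta$, then $\chi_\ell(r,a)=\theta(\pi_\ell r\wedge a)$. So $(m',\chi')$ is orthogonal to $\ell$ if and only if the homomorphism $\chi'-\iota_{m'}\theta$ vanishes on $\pi_\ell(R)$.
\item Let $\mathcal L$ be a set of labels $(m,\chi)$ with $\chi(m)=0$, whose first entries generate the $\Delta$-module $M$. If any two of them, equal or not, are orthogonal, then there is a unique $\theta\in\Theta$ to which all of them belong.
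\item Suppose that $\theta$ is the restriction of $\wt\theta\in C^2(\ol E^S)$ with $d\wt\theta=\omega$. Identify a weight at $\p\notin S$ with the function $\varphi\mapsto w(\varphi,\varphi^*\wt\theta)$. If $\ell$ belongs to $\theta$, then $\Av_\ell$ averages over the translates of $\varphi(\Frob_\p)$ by $\pi_\ell(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) On $R\times M$, the coboundary of $\eta_\ell-\act^*\theta+\pr^*\theta$ is inflated from $R$. Hence $\chi_\ell(r,a)-\theta(\pi_\ell r\wedge a)$ is bilinear. It is equivariant by \eqref{star} and \eqref{invariant}, and it vanishes for $r=\zeta$.

b) Enumerate the labels $(\pi_\ell r,\chi_\ell(r,\cdot))$ with $\ell\in\mathcal L$ and $r\in\Delta\zeta$ as $(m_j,\chi_j)$. By \eqref{star}, the expressions $\chi_\ell(r,\pi_\ell r)$ and $\chi_\ell(r,\pi_{\ell'}r')+\chi_{\ell'}(r',\pi_\ell r)$ are equivariant. So the assumptions imply that the matrix $(\chi_j(m_k))_{j,k}$ is alternating.

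Let $J$ be the free abelian group with basis $(x_j)$, and let $J_0$ be the kernel of the surjection $J\to M$ given by $x_j\mapsto m_j$. Since $\lambda=0$, we have $\omega=d\theta'$ on $J$. The functions $\iota_{x_j}\theta'-\chi_j$ are homomorphisms on $J$, and their values at the $x_k$ form an alternating matrix. After changing $\theta'$ by a cocycle, they are all zero. For $x\in J_0$, the function $\iota_x\theta'$ is then a homomorphism with value $-\chi_j(0)=0$ at $x_j$. So $\theta'(J\wedge J_0)=0$.

By \eqref{hs}, this pairing detects the class of $\theta'$ in $H^2(J;J_0)$. Up to a coboundary, $\theta'$ is therefore inflated from a cochain $\theta$ on $M$, which satisfies $d\theta=\omega|_M$ and $\iota_{m_j}\theta=\chi_j$. The difference of the two sides of \eqref{invariant} is bilinear, because $\theta^g-\theta-h_g\omega$ is a cocycle on $M$. It vanishes for $a=m_j$ by \eqref{star}. So $\theta\in\Theta$. Uniqueness follows from a).

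c) The cochain $\eta_\ell-\act^*\wt\theta+\pr^*\wt\theta$ on $R\rtimes\ol E^S$ vanishes on $\ol E^S$ and has coboundary $-\omega_\ell$. By a) and \eqref{double}, it is inflated from $R\rtimes\Gamma^S$ up to a coboundary. So for unramified $(y,c')$, the twist of the framing $\varphi^*\wt\theta$ differs from $(\pi_\ell(y)\varphi)^*\wt\theta$ by an unramified cocycle. Such a cocycle is a coboundary.
\end{proof}

In the next two lemmas, $S'$ is a set of at most $k$ primes of any size, and we fix weights on $S\cup S'$. All weights are bounded by $1$ in absolute value. The variable primes lie outside $S\cup S'$ and are distinct from one another. The exponents $c$ and $C$ are independent of $k$.

\begin{lemma}\label{bilinear}
Let $2\leq P\leq Y^k$. Let $\q$ range over a set of split primes with norms in $[Y,2Y]$, each carrying a multiple of the weight $w_\ell$. Let $\p$ range over a set of primes with norms in $[P,2P]$, each carrying an invariant weight $w_\p$ with $\Av_\ell w_\p=0$. Then
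\[
\sum_{\p,\q}\sum_\varphi W(\varphi)\ll_k|S|^C\,PY\min(P,Y)^{-c}.
\]
\end{lemma}
\begin{proof}
We may assume that $\min(P,Y)$ exceeds a large power of $|S|$. Let $F$ be the fixed field of $\rho^{-1}(\Delta_1)$, so that $H^1(\Gamma,R)=F^\times/F^{\times n}$. The summand $\mu_n\subseteq R$ singles out a prime $\fQ$ of $F$ above each $\q$. By Minkowski's theorem, there is an element $\alpha_\fQ$ of the size required in Lemma~\ref{large} with $(\alpha_\fQ)=\fQ\fa$ and $|\fa|\ll|S|^C$. At the cost of a factor $|S|^C$, we fix $\fa$ and add the primes below it to $S$. A cocycle $y_\q$ representing $\alpha_\fQ$ is unramified outside $S\cup\{\q\}$ and has $y_\q(t)=\zeta$ at $\q$. Choose a framing $c'_\q$ for it. At the cost of a factor $O_k(|S|^C)$, we assume that the restrictions of $y_\q$ to $\Gamma_v$ for $v\in S\cup S'$ do not depend on $\q$.

The lifts that contribute are $\varphi=\pi_\ell(y_\q)\varphi_1$, where $\varphi_1$ ranges over the lifts unramified outside $S\cup S'\cup\{\p\}$. Choose a framing $c_1$ of each $\varphi_1$, and compute $W(\varphi)$ from $(y_\q,c'_\q)*(\varphi_1,c_1)$. The local factors are as follows.
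\begin{itemize}
\item At $v\in S\cup S'$, the factor is a function of $\q$ times a function of $\varphi_1$.
\item At $v\notin S\cup S'\cup\{\p,\q\}$, it is $w^{\mathrm{ur}}(y_\q,c'_\q)\,w^{\mathrm{ur}}(\varphi_1,c_1)$.
\item At $\q$, it is $w^{\mathrm{ur}}(\varphi_1,c_1)$ times a function of $\q$, by Lemma~\ref{local} b).
\item At $\p$, it is $w^{\mathrm{ur}}(y_\q,c'_\q)$ times a function $H_{\p,\varphi_1}$ of the class of $y_\q$ in
$H^1_{\mathrm{ur}}(\Gamma_\p,R)=(\mathcal O_F/\p\mathcal O_F)^\times\otimes\Z/n\Z$. This function has mean zero because $\Av_\ell w_\p=0$.
\end{itemize}
Multiplying gives $W(\varphi)=f(\q)\,f'(\p,\varphi_1)\,H_{\p,\varphi_1}(\alpha_\fQ)$ with $|f|,|f'|\leq1$. Expand $H_{\p,\varphi_1}$ in nontrivial characters. There are $O_k(|S|^C)$ choices of $\varphi_1$ and of the character for each $\p$, so Lemma~\ref{large} gives the claim.
\end{proof}

We now drop the assumption $\lambda=0$.

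\begin{lemma}\label{trilinear}
For $j=1,2,3$, let $m_j\in M$ generate the $\Delta$-module $M_j$, let $\chi_j\in M^*$, and assume $\lambda(M_1,M_2,M_3)\neq0$. Let $\p_j$ range over a set of split primes with norms in $[P_j,2P_j]$, each carrying a multiple of $w_{m_j,\chi_j}$. If $2\leq P_3\leq P_2^k$, then
\[
\sum_{\p_1,\p_2,\p_3}\sum_\varphi W(\varphi)\ll_k|S|^CP_1P_2P_3\big(P_1^{-1/2}+P_1^C\min(P_2,P_3)^{-c}\big).
\]
\end{lemma}
\begin{proof}
We may assume that $|S|^C\leq P_1$ and $P_1^C\leq\min(P_2,P_3)$. Write $\fr$ for $\p_1$, and $W_\fr$ for $W$. As in the previous proof, we may assume that each $\fr$ comes with a cocycle $z_\fr\in Z^1(\Gamma,M_1)$ that is unramified outside $S\cup\{\fr\}$ and has $z_\fr(t)=m_1$ at $\fr$. Write $\varphi=z_\fr\varphi_1$, where $\varphi_1$ is unramified outside $S\cup S'\cup\{\p_2,\p_3\}$. Split the sum according to the values of $z_\fr$ at the Frobenius elements of $\p_2$ and $\p_3$. Then apply Cauchy--Schwarz to the sum over $(\p_2,\p_3,\varphi_1)$. The diagonal gives the term $P_1^{-1/2}$. It remains to bound
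\begin{equation}\label{off}
\sum_{\p_2,\p_3}\sum_\varphi W_{\fr'}(z\varphi)\ol{W_\fr(\varphi)}
\end{equation}
for fixed $\fr\neq\fr'$, where $z=z_{\fr'}-z_\fr$. Here $\p_2$ and $\p_3$ range over sets of primes at which $z$ vanishes.

Put $A^\sharp=M_1\rtimes A$ and $\omega^\sharp=\act^*\omega-\pr^*\omega$, where now $\act(g,a)=ga$. The map $\rho^\sharp=(z,\rho):\Gamma\to A^\sharp/M$ is surjective, by its inertia at $\fr$. Its lifts are the pairs $(z,\varphi)$, and their framings are the differences of framings of $z\varphi$ and of $\varphi$. So \eqref{off} is a twisted sum for $(A^\sharp,M,\omega^\sharp)$ with the admissible set $S\cup\{\fr,\fr'\}$.

The cocycle $\omega^\sharp$ vanishes on $M$, so Lemmas~\ref{label} to~\ref{bilinear} apply to it. The primes $\p_2$ and $\p_3$ are split for $\rho^\sharp$. Their weights are multiples of those of the labels $\ell=(m_2,0)$ and $(m_3,0)$. For $g\in M_1\subseteq A^\sharp$, formula \eqref{star} reads
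\[
\chi_\ell(gr,m_3)-\chi_\ell(r,m_3)=\pm\lambda(g,\pi_\ell r,m_3).
\]
Since $\lambda$ is equivariant, the right-hand side is not identically zero. So $(m_3,0)$ is not orthogonal to $\ell$. By Lemmas~\ref{local} and~\ref{bilinear}, the sum \eqref{off} is $\ll_k(|S|P_1)^CP_2P_3\min(P_2,P_3)^{-c}$.
\end{proof}

The last obstruction to trivializing $\omega$ causes exact cancellation.

\begin{lemma}\label{linear}
Assume that $\rho$ has a lift, and let $\theta\in\Theta$. One of the following holds.
\begin{enumerate}[label=\alph*)]
\item There are $S_1\supseteq S$ with $|S_1|\leq|S|^C$ and $\wt\theta\in C^2(\ol E^{S_1})$ with $d\wt\theta=\omega$ and $\wt\theta|_M=\theta$.
\item The cocycle $\omega$ is not a coboundary on $\ol E$, and $\sum_\varphi W(\varphi)=0$ for all families of invariant weights.
\end{enumerate}
\end{lemma}
\begin{proof}
In the Hochschild--Serre filtration, $\theta$ trivializes the component of $\omega$ of bidegree $(0,3)$, and \eqref{invariant} says that the resulting component of bidegree $(1,2)$ vanishes. What remains is a class $\gamma\in H^2(\Delta,M^*)$. For $H=\Gamma$ or $H=\Gamma^{S_1}$, its inflation to $H$ maps to the class of $\omega$ in $H^3(H\times_\Delta A;M)$. Since $H^3(H,\mu)=0$, it vanishes if and only if $\theta$ extends to a trivialization of $\omega$ on $H\times_\Delta A$. If $\gamma$ vanishes on $\Gamma$, then Lemma~\ref{small} gives a).

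Assume that it does not. Use a lift to write $\ol E=M\rtimes\Gamma$, and let $x:\ol E\to M$ be the projection. Then $\omega$ is cohomologous to $\pm x\cup\gamma$. By \eqref{homotopy}, shifting framings by a fixed cochain preserves the invariance of weights, so we may assume $\omega=x\cup\gamma$. Lifts are now cocycles $\varphi$, and $M$ acts through the maps $(\varphi,c)\mapsto(\varphi+dg,c+g\cup\gamma)$ for $g\in M$.

If $\gamma_v\neq0$ for some $v$, then local duality gives $g\in M^{\Gamma_v}$ with $j_v(g\cup\gamma)\neq0$. Every invariant weight at $v$ is then zero. Otherwise, $\gamma\in\Sha^2(K,M^*)$ pairs nontrivially with a locally trivial cocycle $\varphi'$. Write $\varphi'_v=dg_v$ and $\varphi'\cup\gamma=dc'$. Using the framing $c+c'$ and invariance, we get
\[
W(\varphi+\varphi')=e\Big(-\sum_vj_v(c'-g_v\cup\gamma)\Big)W(\varphi).
\]
The sum over $v$ is Tate's formula for the pairing, so it is nonzero. In both cases $\sum_\varphi W(\varphi)=0$.

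If $\omega$ were a coboundary, we could identify weights with functions of lifts. Indicator functions of the local conjugacy classes of one global lift would then give a positive sum. So b) holds.
\end{proof}

\section{Large primes}\label{rough}

Return to $\Pi$, $N$, $\cC$, $\rho$, $S$ and $\Lambda$. Let $\cC=\cC'\sqcup\cD$, where $\cC'$ generates $N'$ and $M=N/N'$ is abelian. Put $A=\Pi/N'$ and $B'=B(N',\cC')$.

A \emph{configuration} consists of a lift $\varphi:\Gamma\to A$ of $\rho$, a finite set $P$ of primes outside $S$, and lifts $\psi_v:\Gamma_v\to\Pi$ of $\varphi_v$ for $v\in S\cup P$, such that
\begin{itemize}
\item $\varphi$ is unramified outside $S\cup P$,
\item $\psi_v\in\Lambda_v$ for $v\in S$, and $\psi_\p$ has a type in $\cD$ for $\p\in P$,
\item for each $i\in\cD$, the norms of the primes of type $i$ in $P$ have their product in $(\delta X_i,X_i]$.
\end{itemize}
Its \emph{mass} is $(\#M)^{-1}(\#N')^{-\#(S\cup P)}$. If all $\delta X_i\geq1$, then $\varphi$ is surjective. Indeed, its image meets $M$ in a submodule that contains an inertia group of each type in $\cD$. For $b\in B'$, we form the pairing $\langle b,\psi\rangle$ with $\varphi$ in place of $\rho$.

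Let $u$ be a large fixed number and let $X\to\infty$. Call a configuration \emph{rich} if, for each $i\in\cD$, the set $P$ contains
\begin{itemize}
\item a split prime of type $i$ with norm in $(X^{1/u},X^{u^{-3/4}}]$, and
\item more than $(\#M)^2$ split primes of type $i$ with norms in $(X^{u^{-1/2}},X^{u^{-1/4}}]$.
\end{itemize}
We write $\varepsilon_u$ for quantities that satisfy $\lim_{u\to\infty}\limsup_{X\to\infty}|\varepsilon_u|=0$.

\begin{theorem}\label{roughcount}
Assume that $X^{1/2}\leq X_i\leq X^{O(1)}$ for $i\in\cD$, and that \eqref{cheb} holds with $Y=X^{o(1)}$. Let $y\leq X^{1/u}$ satisfy $\log y\gg_u\log X$ and $|S|\leq y^{2/\sqrt u}$. For $b\in B'$, let $T_b$ be the sum of $\mass\cdot\,e(\langle b,\psi\rangle)$ over the rich configurations in which all primes in $P$ have norm greater than $y$. Then
\[
\frac1{h(N')}\sum_{b\in B'}T_b=(\cB+\varepsilon_u)\,V_y,
\qquad\text{where}\quad V_y=\vol(\Lambda)\,\fS_\cD(y)\prod_{i\in\cD}(1-\delta)X_i.
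\]
\end{theorem}
\begin{proof}
By Lemma~\ref{pt} a), we may assume that $\rho$ has a lift to $A$. Call a quantity \emph{negligible} if it is $\ll_uX^{o(1)}|S|^Cy^{-c}\prod_iX_i$ with $c$ and $C$ independent of $u$. By \eqref{euler}, such a quantity is $o(V_y)$ if $u$ is large.

Fix $b\in B'$ and represent it by $\beta\in C^2(\Pi)$ with $d\beta=\omega\in Z^3(A,\mu)$. For fixed $P$ with fixed types, the contribution to $T_b$ is $\frac1{\#M}\sum_\varphi W(\varphi)$, with the weights
\begin{equation}\label{weights}
w_v(\varphi,c)=\frac1{\#N'}\sum_\psi e\big(j_v(\psi^*\beta-c)\big)\qquad\text{for }v\in S\cup P.
\end{equation}
The sum is over the lifts $\psi$ of $\varphi$ that lie in $\Lambda_v$ or have the given type. These weights are bounded, and they are invariant by \eqref{homotopy}.

We have $\#P=O_u(1)$. We sum over ordered tuples of primes and divide by $(\#P)!$. For each variable, we fix its type, whether it is split, and a dyadic range for its norm, cut at the endpoints in the definition of richness. Apart from being distinct, the variables are then coupled only by the conditions on the products of their norms. Perron's formula removes these conditions at the cost of a power of $\log X$. So we can apply Lemmas~\ref{bilinear} and~\ref{trilinear} to any two or three of the variables, putting the others into $S'$.

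\emph{Step 1: reduction to $\Theta$.} Suppose that $\lambda\neq0$. Expand the weights at split primes in the basis $w_{m,\chi}$ with $\chi\in M^*$. Since $\cD$ generates $M$, there are three types that generate submodules with $\lambda(M_1,M_2,M_3)\neq0$. Richness provides variables of these types, the first in the lower range and the other two in the upper range. By Lemma~\ref{trilinear}, $T_b$ is negligible. In this case $\Theta$ is empty.

Suppose that $\lambda=0$. Expand the weights at split primes in the basis $w_\ell$. By \eqref{torus}, the coefficient of $\ell=(m,\chi)$ in the weight of type $i$ is
\[
\frac1{\#N}\sum_g\ \sum_{g'\in Z_N(g)}e_\p\big(\beta(g\wedge g')-\chi(g'N')\big),
\]
where $g$ ranges over the elements $\tau(\zeta)$ above $m$ with $\tau$ of type $i$. The argument of $e_\p$ has coboundary zero as a function of $g'$, so it is a homomorphism. Its value at $g'=g$ is $-\chi(m)$. Hence only labels with $\chi(m)=0$ occur.

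Consider one assignment of labels to the split variables. By Lemmas~\ref{local} and~\ref{bilinear}, its contribution is negligible unless the labels of any two distinct variables are orthogonal. Assume this. By richness, each type has a label that occurs at least twice. Lemma~\ref{theta} b) applies to the set of repeated labels and gives a unique $\theta\in\Theta$. By Lemma~\ref{theta} a), the other labels also belong to $\theta$. Up to a negligible error, we thus have
\[
T_b=\sum_{\theta\in\Theta}T_{b,\theta},
\]
where $T_{b,\theta}$ collects the assignments in which all labels belong to $\theta$.

If case b) of Lemma~\ref{linear} holds for some $\theta$, then $T_b=0$ and $\omega$ is not a coboundary on $\ol E$. Otherwise we enlarge $S$ so that every $\theta$ extends to a trivialization $\wt\theta$ on $\ol E^S$. The new primes have norms less than $y$. We impose the unramified condition at them, which changes neither side of the claim.

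\emph{Step 2: evaluation of $T_{b,\theta}$.} The cocycle $\beta-\wt\theta$ defines a class $\wt b\in H^2(E^S;N)$ that maps to $b\in H^2(E;N')$. Use $\wt\theta$ to identify weights with functions, and let $\Av$ average over all translates of $\varphi(\Frob_\p)$ by $M$.

Let $\ell_1,\dots,\ell_j$ be labels that belong to $\theta$ and whose first entries generate the module $M$. By Lemma~\ref{theta} c), the $\Av_{\ell_k}$ are commuting projections with product $\Av$. By Lemmas~\ref{local} a) and~\ref{theta} a), $\Av$ therefore fixes $w_\ell$ if $\ell$ belongs to $\theta$ and kills it otherwise. So the weight at a split prime in $T_{b,\theta}$ is $\Av w_\p$. At a prime that is not split, we write
\[
w_\p-\Av w_\p=\sum_{k=1}^j(1-\Av_{\ell_k})\Av_{\ell_{k-1}}\cdots\Av_{\ell_1}w_\p,
\]
taking for the $\ell_k$ the labels in the assignment at hand. The $k$-th term is killed by $\Av_{\ell_k}$, so its contribution is negligible by Lemma~\ref{bilinear}. We may thus replace $w_\p$ by $\Av w_\p$ for all $\p\in P$.

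By \eqref{residue}, the value of $\Av w_\p$ at $\varphi$ is $\frac1{\#N}\sum_\psi e(\partial_\tau\wt b(\psi(\Frob_\p)))$. The sum is over the lifts $\psi$ of $\rho_\p$ of type $i$ whose inertia $\tau$ lifts that of $\varphi$. It vanishes if $\partial_\tau\wt b$ is nontrivial on $Z_N(\tau)$. If this happens for no type in $\cD$, then up to a negligible error
\[
T_{b,\theta}=\sum_\fa e\Big(\sum_{i\in\cD}\partial_i\wt b(\fa_i)\Big)Z_{\wt b}(\fa).
\]
Here $\fa$ ranges over the tuples as in Lemma~\ref{pt} that have $|\fa_i|\in(\delta X_i,X_i]$, are rich, and have no prime factor above a prime of norm at most $y$. The summand is a function on $\prod_i\Cl_i$ whose absolute value has mean $O(\vol(\Lambda))$.

We claim that every element of $\prod_i\Cl_i$ is represented by
\[
(1+\varepsilon_u)\,\fS_\cD(y)\prod_{i\in\cD}\frac{(1-\delta)X_i}{\#\Cl_i}
\]
of these tuples. If we only impose the conditions on the norms and on small prime factors, this follows from \eqref{euler} and Lemma~\ref{sieve} with $s\asymp u$. In a tuple that does not have the shape required in Lemma~\ref{pt}, the product of the relative norms is divisible by some $\p^2$ with $|\p|>y$. The number of such tuples is negligible. By \eqref{cheb}, the primes of $F_i$ above the split primes in either of the two ranges have reciprocal norms adding up to some $L\gg\log u$. Fix the at most $(\#M)^2$ such factors of a tuple that is not rich, and sift out the others by Lemma~\ref{sieve}. This shows that the proportion of tuples that are not rich is $\ll(1+L)^{(\#M)^2}e^{-L}=\varepsilon_u$. The claim follows.

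Lemma~\ref{pt} b) and the orthogonality of characters now give
\begin{equation}\label{ttheta}
T_{b,\theta}=\Big(\frac1{h(M)}\sum_{\xi:\ \wt b+\xi\in B(N,\cC)}\widehat\Lambda(\wt b+\xi)+\varepsilon_u\Big)V_y.
\end{equation}
We have used Lemma~\ref{inflation} to view $B(N,\cC)$ inside $H^2(E;N)$, and the fact that $\wt b+\xi$ has the same residues at $\cC'$ as $b$. The sum can be taken over all $\xi\in H^1(\Gamma,M^*)$, because a class ramified outside $S$ has a residue that is ramified outside $S$. Formula \eqref{ttheta} also holds if some $\partial_\tau\wt b$ is nontrivial on $Z_N(\tau)$, since the sum is then empty.

\emph{Step 3: multiplicities.} By \eqref{hs}, as $\theta$ and $\xi$ vary, $\wt\theta-\xi$ runs exactly once through the trivializations of $\omega$ in $C^\bullet(\ol E)/C^\bullet(\Gamma)$, up to coboundaries. Consider the exact sequence
\begin{multline*}
0\to H^1(\ol E;M)\to H^1(E;N)\to H^1(E;N')\\
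\to H^2(\ol E;M)\to H^2(E;N)\to H^2(E;N')\to H^3(\ol E;M).
\end{multline*}
It shows that $\wt b+\xi$ runs through the preimages of $b$ in $H^2(E;N)$, meeting each of them $h(M)h(N')/h(N)$ times. In the cases in which we found $T_b$ to be negligible or zero in Step~1, the class $b$ has no preimage. Every element of $B(N,\cC)$ maps into $B'$, by Lemma~\ref{inflation}. Summing \eqref{ttheta} over $\theta$ and $b$ therefore proves the theorem.
\end{proof}

\section{Solvable groups}\label{induction}

We prove Theorem~\ref{general} by induction on $r$. For $r=0$, we have $\cN=V=\cB=1$. Let $r\geq1$, and use the notation of section~\ref{rough} with $\cD=\cC_r$ and $X=\min_{i\in\cD}X_i$. Then $|S|=X^{o(1)}$. The theorem concerns arbitrary sequences, so the induction hypothesis holds uniformly in any family of problems that satisfies its assumptions uniformly.

Sort the lifts counted by $\cN$ according to their reduction $\varphi$ modulo $N'$ and the set $P$ of primes outside $S$ with types in $\cD$, together with these types. Each part is counted by a problem for $N'$, $\cC'$, $\varphi$ and $S\cup P$, which satisfies (i) to (iii). Let $\fS'(\varphi,P)$ be the Euler product $\fS_{\cC'}(1)$ of this problem, and let $a'_\p(\varphi)$ be its coefficient at $\p$. So $\#N'\cdot a'_\p(\varphi)$ is the number of lifts of $\varphi_\p$ with a type in $\cC'$. By induction,
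\begin{equation}\label{fibers}
\cN=\prod_{i\in\cC'}(1-\delta)X_i\cdot\sum_{\text{configurations}}\mass\cdot\,\fS'(\varphi,P)\cdot\Xi,
\end{equation}
where $\Xi=O(1)$. For the $\varphi$ that satisfy \eqref{cheb}, we can take
\[
\Xi=\frac1{h(N')}\sum_{b\in B'}e(\langle b,\psi\rangle)+o(1).
\]

Through $\varphi$, each irreducible character of $A/\Pi_0$ cuts out a field of discriminant $X^{O(1)}$. Apply Theorem~\ref{los} with $\varepsilon$ so small that there are $O(X^{1/2})$ exceptions. Call $\varphi$ \emph{exceptional} if a character that is nontrivial on $M$ cuts out one of these exceptional fields. The kernel of this character fails to contain some type $i\in\cD$, so all primes of type $i$ in $P$ ramify in the field. For a given field, this leaves $X^{o(1)}$ choices for these primes. For given $P$, the total mass and $\fS'(\varphi,P)$ are at most $X^{o(1)}$. Hence the exceptional $\varphi$ contribute $O(X^{-1/2+o(1)}V)$ to \eqref{fibers}.

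Let $\varphi$ not be exceptional. It then satisfies \eqref{cheb} for the characters that are nontrivial on $M$, and hence for all nontrivial characters if $\rho$ does. The number $a'_\p(\varphi)$ is a class function of $\varphi(\Frob_\p)\in A/\Pi_0$. Its mean over a coset of $M$ is $\sum_{i\in\cC'}a_{i,\p}$, so the difference of the two is a combination of characters that are nontrivial on $M$. For $\log y\gg\log X$ it follows that
\begin{equation}\label{truncate}
\fS'(\varphi,P)=(1+o(1))\,\fS_{\cC'}(y)\prod_{\p\notin S\cup P,\ |\p|\leq y}\Big(1+\frac{a'_\p(\varphi)}{|\p|}\Big).
\end{equation}
This does not require $\rho$ to satisfy \eqref{cheb}.

We use \eqref{truncate} with $y=z=X^{c_0}$, for a small constant $c_0>0$, and expand the product. A \emph{marked configuration} is a configuration together with a set $P'$ of primes outside $S\cup P$ of norm at most $z$, and with a lift of $\varphi_\p$ with a type in $\cC'$ for each $\p\in P'$. We give it the measure
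\[
\nu=\mass\cdot\prod_{\p\in P'}\frac1{\#N'\cdot|\p|}\cdot\frac{\fS_{\cC'}(z)\prod_{i\in\cC'}(1-\delta)X_i}{V}.
\]
By \eqref{residue}, including the lifts at $P'$ does not change $\langle b,\psi\rangle$ for $b\in B'$. The exceptional $\varphi$ have measure $o(1)$, by the same estimate as before. If $\|\nu\|$ is the total measure, then \eqref{fibers} gives $\cN\ll(1+\|\nu\|)V$. If $\rho$ satisfies \eqref{cheb}, it gives
\begin{equation}\label{integral}
\frac\cN V=\frac1{h(N')}\sum_{b\in B'}\int e(\langle b,\psi\rangle)\,d\nu+o(1+\|\nu\|).
\end{equation}

A \emph{$y$-pattern} $\fd$ is a set of primes outside $S$ of norm at most $y$, each equipped with a type $i(\p)\in\cC$. We write $|\fd|$ for the product of their norms. A marked configuration has a $y$-pattern, consisting of the primes of norm at most $y$ in $P\cup P'$. We compare $\nu$ with the probability measure
\[
\PP(\fd)=\prod_{\p\in\fd}\frac{a_{i(\p),\p}}{|\p|}\cdot\frac{\fS_\cC(y)}{\fS_\cC(1)}
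\]
on $y$-patterns. Under $\PP$, the primes occur independently, each with probability $O(1/|\p|)$. For every fixed $k$, the expectation of $|\fd|^{k/\log y}$ is bounded uniformly in $y\geq2$. Hence
\begin{equation}\label{rankin}
\PP(|\fd|>y^t)\ll_ke^{-kt}.
\end{equation}
The proof of the next lemma follows the method of Shiu \cite{Shi}.

\begin{lemma}\label{domination}
Let $2\leq y=X^{1/s}\leq z$ and let $\mathcal E$ be a set of $y$-patterns. The marked configurations with pattern in $\mathcal E$ have measure $\ll C^s\,\PP(\mathcal E)+e^{-s}$.
\end{lemma}
\begin{proof}
Let $\fd$ be a $y$-pattern with $|\fd|\leq z^2$. Consider the marked configurations whose pattern contains $\fd$ and in which all other primes of $P\cup P'$ have norm greater than $\sqrt y$. We first show that their measure is
\begin{equation}\label{one}
\ll C^s\,\PP(\fd).
\end{equation}
Move the primes of $\fd$ into $S$, letting $\Lambda_\p$ consist of all lifts of type $i(\p)$. This multiplies $\vol(\Lambda)$ by $\prod_{\p\in\fd}a_{i(\p),\p}$, and it divides $X_i$ by the norms of the primes of type $i$ in $\fd$. Summing over the other primes of $P'$ gives a factor at most $\prod_{\sqrt y<|\p|\leq z}(1+C/|\p|)\ll s^C$. There are $O(s)$ other primes in $P$, each with a bounded number of lifts. So the total mass of the underlying configurations is $\ll C^s\sum_\fa Z_0(\fa)$, where the $\fa_i$ have no prime factors above primes of norm at most $\sqrt y$. If $c_0$ is small, Lemmas~\ref{pt} b) and~\ref{sieve} apply. With \eqref{euler}, they bound the measure by
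\[
\ll C^s\prod_{\p\in\fd}\frac{a_{i(\p),\p}}{|\p|}\cdot\frac{\fS_\cD(\sqrt y)\,\fS_{\cC'}(z)}{\fS_\cC(1)}.
\]
Since $\fS_\cD(\sqrt y)\fS_{\cC'}(z)\ll\fS_\cC(y)$, this proves \eqref{one}. It takes care of the patterns in $\mathcal E$ with $|\fd|\leq z^2$.

If $|\fd|>z^2$, order the primes of $\fd$ by norm, and let $\fd'$ be the shortest initial segment with $|\fd'|>z$. Then $|\fd'|\leq z^2$. The largest norm in $\fd'$ lies in $(\sqrt{y'},y']$ for some $y'=X^{1/s'}\geq2$ with $s'\in\{s,2s,4s,\dots\}$. Apply \eqref{one} to the $y'$-pattern $\fd'$ and sum over $\fd'$ using \eqref{rankin}. For large $k$, the result is $\ll\sum_{s'}C^{s'}e^{-kc_0s'}\ll e^{-s}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{general}]
Taking $y=z$ in Lemma~\ref{domination} gives $\|\nu\|\ll1$, and hence $\cN\ll V$.

Now assume \eqref{cheb}. We look for a gap that separates the small primes from the large ones. Let $u$ be a large integer. There is an integer $C_0$ such that a random pattern has no prime with norm in $(y,y^u]$ with probability $\gg u^{-C_0}$. Put $J=u^{C_0+1}$ and $y_j=X^{u^{j-J-1}}$ for $0\leq j\leq J$. Thus $y_j=y_{j-1}^u$ and $y_J=X^{1/u}$. Call a marked configuration \emph{good} if
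\begin{itemize}
\item it is rich,
\item for some $1\leq j\leq J$, no prime in $P\cup P'$ has norm in $(y_{j-1},y_j]$, and
\item for the least such $j$, its $y_j$-pattern $\fd$ satisfies $|\fd|\leq y_{j-1}^{\sqrt u}=y_j^{1/\sqrt u}$.
\end{itemize}
These conditions only depend on the $X^{u^{-1/4}}$-pattern. Under $\PP$, the first fails with probability $\varepsilon_u$, by \eqref{cheb}. The second fails with probability $O(e^{-cu})$, by independence. The third fails with probability $O(Je^{-\sqrt u})$, by \eqref{rankin}. For each fixed large $s$, Lemma~\ref{domination} shows that the marked configurations that are not good have measure $\ll C^s\varepsilon_u+e^{-s}$. Since $s$ is arbitrary, their measure is $\varepsilon_u$.

Fix a pair $(j,\fd)$ as in the third condition and put $y=y_j$. Among the marked configurations with $y$-pattern $\fd$, the good ones are exactly the rich ones. We sum over the primes of $P'$ of norm greater than $y$ by comparing \eqref{truncate} for $y$ and for $z$. This replaces $\fS_{\cC'}(z)$ by $\fS_{\cC'}(y)$, with an error whose sum over all $(j,\fd)$ is $o(1)$. Then we move the primes of $\fd$ into $S$, as in the proof of Lemma~\ref{domination}. By \eqref{residue}, this does not change $\cB$.

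Theorem~\ref{roughcount} now applies. It shows that the contribution of $(j,\fd)$ to \eqref{integral} is
\[
(\cB+\varepsilon_u)\prod_{\p\in\fd}\frac{a_{i(\p),\p}}{|\p|}\cdot\frac{\fS_\cD(y)\,\fS_{\cC'}(y)}{\fS_\cC(1)}=(\cB+\varepsilon_u)\,\PP(\fd),
\]
uniformly in $(j,\fd)$. The pairs $(j,\fd)$ describe disjoint events of total probability $1-\varepsilon_u$. Hence $\cN/V=\cB+\varepsilon_u$, and letting $u\to\infty$ completes the proof.
\end{proof}

\end{document}
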